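\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rate}{\mathsf{c}}
\newcommand{\kL}{\kappa_{\mathrm{L}}}
\newcommand{\kR}{\kappa_{\mathrm{R}}}
\newcommand{\tmix}{t^N_{\textup{mix}}}
\numberwithin{equation}{section}

\title{Universality of cutoff for driven lattice gases with open boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exclusion processes on a segment whose jump rates depend on the surrounding configuration, and whose two ends are governed by arbitrary local mechanisms. We assume that the bulk dynamics preserves the Bernoulli measures, that its flux is concave, and that all moves of the open TASEP are allowed. Neither monotonicity nor integrability is required. Each end has a capacity, and we show that the mixing time is linear if and only if the two capacities differ. In this case cutoff occurs, at a time given explicitly by the capacities and the flux. In particular, this proves the conjectured cutoff for the open ASEP in the high and low density phase.
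\end{abstract}

\section{Introduction}

Exclusion processes with open boundaries are standard models of systems held out of equilibrium by a flow of particles. The simplest is the \textbf{open TASEP}, with entry rate $\alpha$, exit rate $\beta$, and jumps to the right at rate $1$. Elboim and Schmid \cite{ES} proved that in its high density phase $\beta<\hat\alpha:=\min(\alpha,\frac12)$, this chain has cutoff on a segment of length $N$ at time
\begin{equation}\label{eq:ES}
 \frac{1-2\beta}{\hat\alpha(1-\hat\alpha)-\beta(1-\beta)}\,N .
\end{equation}
Their proof uses last passage percolation and exact formulas. The answer, however, is a difference of two masses divided by a difference of two currents, and this makes sense for any driven lattice gas.

In this paper, we prove that \eqref{eq:ES} is a special case of a general law. We allow interactions between the particles and arbitrary local dynamics at the two ends. Such systems are in general not attractive, so there is no monotone coupling and there are no second class particles. Their stationary distribution is unknown, even close to the end that feeds the system.

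\subsection{Model and results}

Fix $R\geq1$. Let $\rate\geq0$ be a function on $\{0,1\}^{\Z}$ which depends only on the sites in $(-R,R]$ and vanishes when $\eta(0)=\eta(1)$. Write $f_x$ for the translate of a function $f$ by $x$ sites to the right. Let $\eta^{x}$ be the configuration $\eta$ with the values at $x$ and $x+1$ exchanged, and set $\nabla_xf(\eta)=f(\eta^{x})-f(\eta)$. The \textbf{open lattice gas} is the Markov chain $(\eta_t)_{t\geq0}$ on $\{0,1\}^N$ with generator
\[
 \cL=\cL_{\mathrm{left}}+\sum_{x=R}^{N-R}\rate_x\nabla_x+\cL_{\mathrm{right}} .
\]
The \textbf{boundary mechanisms} $\cL_{\mathrm{left}}$ and $\cL_{\mathrm{right}}$ are arbitrary Markov generators on $\{0,1\}^{2R}$, independent of $N$, which act on the first and the last $2R$ sites. Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$. We make three assumptions throughout.
\begin{itemize}
\item[(A1)] Each \textbf{TASEP move} has a positive rate whenever the exclusion rule allows it. These moves are the entry of a particle at site $1$, a jump by one site to the right, and the exit of a particle at site $N$.
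\item[(A2)] There is a local function $\omega$ with $\rate(\eta^{0})-\rate(\eta)=\omega_1(\eta)-\omega(\eta)$.
\item[(A3)] The \textbf{flux} $j(\rho):=\nu_\rho[\rate(\eta)(\eta(0)-\eta(1))]$ is concave and not identically zero.
\end{itemize}
Condition (A2) is equivalent to the invariance of the measures $\nu_\rho$ under the bulk dynamics on $\Z$; see \cite{QV}. We may assume that $\omega$ depends only on the sites in $(-R,R]$. An example is the rate
\[
 \rate(\eta)=\eta(0)(1-\eta(1))\big(1+\sigma(1-\eta(-1)-\eta(2))\big),\qquad |\sigma|\leq\tfrac13 ,
\]
from the Katz--Lebowitz--Spohn family \cite{KLS}, which is not attractive for $\sigma\neq0$.

The flux is a polynomial with $j(0)=j(1)=0$. Hence it is strictly concave, with a unique maximizer $\rho_\ast\in(0,1)$. For $\kappa\in[0,j(\rho_\ast)]$, let $\rho_-(\kappa)\leq\rho_+(\kappa)$ be the solutions of $j(\rho)=\kappa$ in $[0,1]$.

The \textbf{half-line process} is obtained by taking $N=\infty$ and omitting $\cL_{\mathrm{right}}$. The \textbf{current} of a stationary measure is the mean net rate at which $\cL_{\mathrm{left}}$ creates particles. We define the \textbf{capacity} of the left end by
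\[
 \kL:=\text{the largest current of a stationary measure of the half-line process}.
\]
The capacity $\kR$ is defined in the same way from the process on $(-\infty,N]$ and the net rate at which $\cL_{\mathrm{right}}$ removes particles. We will see that both lie in $[0,j(\rho_\ast)]$. We call $\kL<\kR$ the \textbf{low density phase} and $\kL>\kR$ the \textbf{high density phase}.

By (A1), the open lattice gas has a unique stationary distribution $\mu_N$. Its \textbf{mixing time} is
\[
 \tmix(\varepsilon):=\inf\Big\{t\geq0\colon \max_{\eta}\big\|\P(\eta_t\in\cdot\mid\eta_0=\eta)-\mu_N\big\|_{\mathrm{TV}}<\varepsilon\Big\}.
\]
Our main result is the following.

\begin{thm}\label{thm:cutoff}
Suppose that $\kL\neq\kR$, and let $\kappa=\min(\kL,\kR)$. Then for all $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:main}
 \lim_{N\to\infty}\frac{\tmix(\varepsilon)}{N}=\frac{\rho_+(\kappa)-\rho_-(\kappa)}{|\kL-\kR|}.
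\end{equation}
Moreover, the real parts of the non-zero eigenvalues of $\cL$ are bounded away from zero, uniformly in $N$.
\end{thm}

The limit does not depend on $\varepsilon$, so the chain exhibits \textbf{cutoff}. The condition on the capacities cannot be dropped.

\begin{thm}\label{thm:equal}
If $\kL=\kR$, then $\tmix(\varepsilon)/N\to\infty$ for all $\varepsilon\in(0,1)$.
\end{thm}

We also determine the stationary phase diagram, and we compute the capacities in the usual cases.

\begin{thm}\label{thm:phase}
The current of $\mu_N$ converges to $\min(\kL,\kR)$. Let $\rho=\rho_-(\kL)$ in the low density phase, and $\rho=\rho_+(\kR)$ in the high density phase. Then in $\mu_N$-probability,
\[
 \frac1N\max_{x\leq N}\Big|\sum_{y\leq x}\eta(y)-\rho x\Big|\to0 .
\]
If $\nu_u$ is stationary for the half-line process for some $u\leq\rho_\ast$, then $\kL=j(u)$. The same holds for $\kR$ with $u\geq\rho_\ast$.
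\end{thm}

The last statement applies to the standard reservoirs, for which the bulk rates are averaged over Bernoulli variables outside the segment. It also applies to the \textbf{open ASEP}. There, particles jump to the right at rate $1$ and to the left at rate $q\in[0,1)$. They enter and exit at site $1$ at rates $\alpha>0$ and $\gamma\geq0$, and they exit and enter at site $N$ at rates $\beta>0$ and $\delta\geq0$. Set
\[
 a=\frac{1-q-\alpha+\gamma+\sqrt{(1-q-\alpha+\gamma)^2+4\alpha\gamma}}{2\alpha},\qquad \hat a=\max(a,1),
\]
and define $b$ and $\hat b$ in the same way from $(\beta,\delta)$.

\begin{cor}\label{cor:ASEP}
For the open ASEP with $b>\hat a$, and all $\varepsilon\in(0,1)$,
\[
 \lim_{N\to\infty}\frac{\tmix(\varepsilon)}{N}=\frac{(\hat a+1)^2(b+1)(b-1)}{(1-q)(\hat ab-1)(b-\hat a)} .
\]
For $a>\hat b$, the same holds with $a$ and $b$ exchanged.
\end{cor}

This proves Conjecture 1.8 of \cite{GNS} and the first part of Conjecture 1.3 of \cite{ES}. For $q=\gamma=\delta=0$, it reduces to \eqref{eq:ES}.

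\subsection{Why the capacities determine the mixing time}

Suppose that $\kL<\kR$, and start from the density $\rho_+(\kL)$. This is the largest density at which the left end can still inject at its full capacity. Particles then enter at rate $\kL$ and leave at rate $\kR$, so the excess mass $(\rho_+(\kL)-\rho_-(\kL))N$ is drained at rate $\kR-\kL$. This takes the time in \eqref{eq:main}. A denser initial condition takes no longer, as it blocks the entrance for a while. The main work is to show that once the excess mass has left, all microscopic information on the initial condition has left with it.

\subsection{Related work}

The closest results are those of \cite{ES} for the open TASEP, and of Gantert, Nestoridi and Schmid \cite{GNS}. The latter proved that the open ASEP mixes in time of order $N$ in the high and low density phase, and that it has cutoff when one entrance is blocked; see also \cite{HS}. On the closed segment, cutoff for the ASEP is due to Labb\'e and Lacoin \cite{LL}, who also located it through a hydrodynamic limit. Mixing times of order $N^{3/2}$ are known for the open TASEP at maximal current \cite{Sc,SS}, and for the open ASEP at the triple point under Liggett's condition \cite{FS}. All these arguments use monotonicity. For symmetric exclusion, general cutoff theorems were obtained in \cite{Sa,HKS}.

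The principle that the flux and one effective parameter per boundary determine the phase diagram goes back to Krug \cite{Kr} and to Popkov and Sch\"utz \cite{PS}. Bahadoran \cite{Ba} proved it for a class of attractive systems. Boundary mechanisms that depend on several sites were studied for the TASEP by Sonigo \cite{So}. A positive spectral gap for the open ASEP in the high and low density phase was derived from the Bethe ansatz in \cite{GE}.

Hydrodynamic limits beyond shocks are classical for attractive systems \cite{Re,BGRS}. Without attractiveness, Yau's method \cite{Ya} covers smooth solutions, and the method of \cite{FT} needs a diverging artificial viscosity. We therefore prove the hydrodynamic limit that we need.

\subsection{Main ideas for the proofs}

We read configurations from left to right, and we couple two copies of the process so that they agree for as long as possible in this order \cite{Vo}. The position $X$ of their first disagreement replaces the second class particle.

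The first ingredient is an entropy inequality for the conditional law of a site given the sites to its left, with weights depending on the height function. It yields the Hopf--Lax formula, and it shows that a macroscopically flat region quickly acquires a small entropy. It is a microscopic form of the fact that one entropy selects the right solution when the flux is concave. This fact is due to Panov \cite{Pa}, and our weights are modelled on its proof by De Lellis, Otto and Westdickenberg \cite{DOW}. Local equilibrium is deduced from entropy dissipation as in \cite{GPV}.

The second ingredient is an $L^2$ estimate, which says that under $\nu_r$ information travels at speed $j'(r)$, up to exponentially small errors. We conjugate the generator by an exponential weight in the manner of Combes and Thomas \cite{CT}. We then prove a commutator bound of Mourre type \cite{Mo} in the orthogonal basis used in \cite{LY}. The exponential gain beats the small entropy, and it follows that $X$ cannot fall behind a characteristic.

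Consequently, the height function to the right of $X$ is not slowed down by anything to the left of $X$. As long as the copies differ, it grows at rate $\kR$, while the left end supplies particles only at rate $\kL$. This cannot last beyond the time \eqref{eq:main}. Comparisons between currents and discrepancies appear for attractive systems in \cite{BS,GNS}. We express ours through a Lyapunov function at one large fixed scale. The same function shows that a boundary mechanism cannot get stuck in a slow state: unless it is jammed, it works at full capacity.

\subsection{Outline of the paper}

Section \ref{sec:couplings} describes the couplings. Section \ref{sec:hydro} contains the hydrodynamic estimates in the bulk, and Section \ref{sec:info} follows the first disagreement along characteristics. In Section \ref{sec:capacity}, we construct the Lyapunov function and study the capacities. Sections \ref{sec:upper} and \ref{sec:lower} give the upper and lower bounds on the mixing time. The entropy inequality is proved in the appendix.

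\subsection{Open questions}

Our arguments do not give the order of the mixing time for equal capacities. The results for the TASEP suggest the following.

\begin{conj}
The mixing time is of order $N^2$ if $0<\kL=\kR<j(\rho_\ast)$, and of order $N^{3/2}$ if $\kL=\kR=j(\rho_\ast)$ and $j''(\rho_\ast)<0$. There is no cutoff in either case.
\end{conj}

It would also be interesting to replace the Bernoulli measures in (A2) by Gibbs measures.

\subsection{Constant policy}

The rates are fixed. Constants $C,c>0$ may depend on them and on parameters fixed earlier in a proof, but never on $N$ or on the initial condition. An event holds \textbf{with high probability} if its probability tends to one as the time scale tends to infinity, uniformly over the system sizes, initial conditions and sites under consideration. Terms $o(1)$ are uniform in the same sense. We omit integer parts.

\section{Couplings for the open lattice gas}\label{sec:couplings}

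\subsection{Height functions and the graphical construction}

We allow $N=\infty$. A \textbf{height function} of $\eta$ is an integer-valued function $H$ on $[0,N]\cap\Z$ with $H(x-1)-H(x)=\eta(x)$. We let $H_t(0)-H_0(0)=J_t$ be the net number of particles created by $\cL_{\mathrm{left}}$ up to time $t$. A jump across a bulk bond $(x,x+1)$ then changes only $H(x)$. We write $M(x)=H(0)-H(x)$ for the number of particles in $[1,x]$, and we call $0$ and $N$ the \textbf{ends}.

The map $H(x)\mapsto H(N-x)-x$ reflects space and exchanges particles with holes. It preserves our assumptions, replaces $j(\rho)$ by $j(1-\rho)$, and exchanges the two capacities. Up to reflection and an additive constant, it turns $H(x)+rx$ into $H(x)+(1-r)x$. This is what we mean by symmetry.

We drive each bulk bond and each mechanism by a Poisson clock with uniform marks. An update involves at most $2R$ consecutive sites. The clock rate is taken large enough to cover also the auxiliary processes introduced below. As $|H_t(x)-H_0(x)|$ is at most a constant times the number of rings near $x$,
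\begin{equation}\label{eq:moment}
 \E\exp\big(A|H_T(x)-H_0(x)|/T\big)\leq e^{CA}\qquad\text{for }1\leq A\leq T.
\end{equation}

\begin{lem}\label{lem:speed}
There is a constant $V\geq\|j'\|_\infty+2$ such that the following holds for every interval $I$ and all $d\geq Vt$. Outside an event of probability $Ce^{-d/V}$, the heights on $I$ up to time $t$ are determined by the initial heights and the clocks within distance $d$ of $I$.
\end{lem}

\begin{proof}
An influence over distance $d$ requires a chain of $k\geq d/(2R)-1$ successive rings of overlapping clocks. The expected number of such chains is at most $C(Ct)^k/k!$.
\end{proof}

Up to this error in total variation, we may thus change the rates and the initial condition beyond distance $d$ from $I$. Similarly, for a deterministic initial condition, the heights on two intervals at distance $3d$ are independent up to this error.

By (A1), we can arrange that each TASEP move, when allowed, is triggered by a fixed set of marks of positive measure. To \textbf{force} a finite sequence of TASEP moves in a finite window means to condition on the event that exactly these moves are triggered during a given time interval, and that no other ring involves the window. This event has positive probability and is independent of the clocks that do not involve the window.

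\subsection{The maximal agreement coupling}

For two height functions, let
\[
 X=\inf\{x\colon H^1(x)\neq H^2(x)\}
\]
be their \textbf{first disagreement}. Given two initial conditions, let $d_t(x)$ be the total variation distance between the laws of $H^1_t$ and $H^2_t$, restricted to $[0,x]$. The next lemma is Theorem 1.2 of \cite{Vo}, applied to the sequences $(H^i_t(x))_{x\geq0}$.

\begin{lem}\label{lem:agree}
There is a coupling of $H^1_t$ and $H^2_t$ whose first disagreement $X_t$ satisfies $\P(X_t\leq x)=d_t(x)$ for all $x$ simultaneously.
\end{lem}

We call it the \textbf{maximal agreement coupling}. By Lemma \ref{lem:speed}, it satisfies
\begin{equation}\label{eq:tail}
 \P(X_t<X_0-d)\leq Ce^{-d/V}\qquad\text{for all }d\geq Vt .
\end{equation}

\section{Hydrodynamic estimates in the bulk}\label{sec:hydro}

\subsection{A weighted entropy inequality}

Fix $K$. The \textbf{closed process} on $[-KT,KT]$ performs only those exchanges $\rate_x\nabla_x$ whose rates are determined by the sites of this interval. Its height at the left endpoint is a deterministic constant. Start it from a law with full support, and define the random variables
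\[
 \phi_n=\phi_n(t):=\P\big(\eta_t(n)=1\mid\eta_t(y),\,y<n\big).
\]
Let $S(u)$ be the sum of $u\log u+(1-u)\log(1-u)$ and an affine function, and let $Q$ be any primitive of $S'j'$. Let $w(t,x,z)\geq0$ be smooth and bounded with bounded derivatives, and let it vanish for $x$ outside a compact subset of $(-K,K)$. In the next statement, $w$ and its partial derivatives are evaluated at $(t,n,H_t(n-1))/T$, while $S$, $Q$ and $j$ are evaluated at $\phi_n(t)$.

\begin{prop}\label{prop:entropy}
Let $\Phi(t)=T^{-1}\sum_n\E[wS]$. As $T\to\infty$, uniformly in the initial law,
\[
 \Phi(T)-\Phi(0)\leq\frac1{T^2}\int_0^T\sum_n\E\big[w_tS+w_xQ+w_z(jS-\phi_nQ)\big]\,dt+o(1).
\]
\end{prop}

The proof is in Appendix \ref{app}. To treat a deterministic initial configuration, we mix it with the uniform law, giving the latter weight $1/T$. This changes probabilities by $o(1)$.

For $r\in(0,1)$, let $s_r(u)=u\log\frac ur+(1-u)\log\frac{1-u}{1-r}$ and $q_r(u)=\int_r^us_r'j'$. Then $|q_r|\leq\|j'\|_\infty s_r$. Concavity enters through the function
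\[
 B_r(u):=(j(u)-j(r))s_r(u)-(u-r)q_r(u).
\]
Let $\ell$ be the affine function that agrees with $j$ at $r$ and at $u$. From $s_r(u)=\int_r^u(u-v)s_r''(v)\,dv$ and $q_r(u)=\int_r^u(j(u)-j(v))s_r''(v)\,dv$, we obtain
\begin{equation}\label{eq:B}
 B_r(u)=(u-r)\int_r^u\frac{j(v)-\ell(v)}{v(1-v)}\,dv\geq c|u-r|^{\deg j+2}.
\end{equation}
The last bound holds uniformly in $r$, since $-j''$ is a non-zero polynomial which is non-negative on $[0,1]$.

\subsection{The Hopf--Lax formula}

The next lemma applies to the open and the closed process, and to the process on $\Z$.

\begin{lem}\label{lem:compare}
Fix $r\in(0,1)$ and $\delta>0$. If $x$ has distance at least $3VT$ from the ends, then with high probability
\[
 \min_{|y-x|\leq VT}\big(H_0(y)+ry\big)-\delta T\leq H_T(x)+rx-j(r)T\leq\max_{|y-x|\leq VT}\big(H_0(y)+ry\big)+\delta T .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:speed}, it suffices to consider $x=0$ for the closed process on $[-2VT,2VT]$. Let $\chi(t,x)=\chi_0(|x|+\|j'\|_\infty t)$, where $\chi_0$ is smooth and non-increasing, equals $1$ on $[0,V-1]$, and vanishes on $[V,\infty)$. For $a>0$ and a real number $\gamma$, apply Proposition \ref{prop:entropy} with
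\[
 S=s_r+a,\qquad Q=q_r+aj'(r),\qquad w=\chi(t,x)\,W\big(z+rx-(j(r)+\gamma)t\big).
\]
Writing $D_r(u)=j(r)+j'(r)(u-r)-j(u)$, the integrand equals
\begin{equation}\label{eq:integrand}
 W\cdot(\chi_tS+\chi_xQ)+\chi W'\cdot\big(B_r-aD_r-\gamma(s_r+a)\big).
\end{equation}
The first term is non-positive, because $|Q|\leq\|j'\|_\infty S$. Note also that $0\leq D_r\leq Cs_r$.

For the lower bound, normalize the minimum to be zero, and take $\gamma=-\delta/4$. Let $W$ be non-increasing, equal to $1$ on $(-\infty,-\delta/2]$ and to $0$ on $[-\delta/4,\infty)$. For small $a$, the last bracket in \eqref{eq:integrand} is non-negative. Hence $\Phi(T)\leq\Phi(0)+o(1)=o(1)$. On the event $H_T(0)\leq(j(r)-\delta)T$, the weight at time $T$ equals $1$ at $c\delta T$ sites. As $S\geq a$, this event has probability $o(1)$.

For the upper bound, normalize the maximum to be zero, take $\gamma=\delta/4$, and replace $W(z)$ by $W(-z)$. The bracket is non-positive for $a\geq\max B_r/\gamma$, and we conclude in the same way.
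\end{proof}

Take any sequence of systems, initial laws and sites $x_T$, with $T\to\infty$. The functions
\[
 (t,x)\mapsto T^{-1}\big(H_{tT}(x_T+xT)-H_0(x_T)\big)
\]
are tight for locally uniform convergence, since heights are $1$-Lipschitz in space and their increments in time are bounded by Poisson counts. We call any subsequential limit in law $h$ a \textbf{scaling limit}, and we allow ourselves to add a constant to it. It is Lipschitz, with $-1\leq\partial_xh\leq0$. Set
\[
 j^\ast(v):=\max_{u\in[0,1]}\big(j(u)-uv\big).
\]
This function is convex and $C^1$. It satisfies $(j^\ast)'(j'(u))=-u$, and it is strictly convex on $[j'(1),j'(0)]$.

\begin{prop}\label{prop:HL}
Almost surely, every scaling limit satisfies
\begin{equation}\label{eq:Lax}
 h(s,x)\leq h(t,x)\leq h(s,y)+(t-s)j^\ast\Big(\frac{x-y}{t-s}\Big)
\end{equation}
for all $s<t$ and all $x,y$ in its domain, including the ends. If $x$ has distance more than $Vt$ from the ends, then
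\begin{equation}\label{eq:HL}
 h(t,x)=\min\Big\{h(0,y)+tj^\ast\Big(\frac{x-y}{t}\Big)\colon\frac{x-y}t\in[j'(1),j'(0)]\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{lem:compare} and the Markov property give
\begin{equation}\label{eq:local}
 \min_{|y-x|\leq V\tau}\big(h(t-\tau,y)+ry\big)\leq h(t,x)+rx-j(r)\tau\leq\max_{|y-x|\leq V\tau}\big(h(t-\tau,y)+ry\big)
\end{equation}
whenever $x$ has distance more than $3V\tau$ from the ends. This holds first for rational parameters, and then by continuity for all of them, including $r\in\{0,1\}$. Suppose that $\psi$ is $C^1$ and that $h-\psi$ has an interior local minimum. Taking $r=-\partial_x\psi$ at this point and $\tau\to0$, we get $\partial_t\psi\geq j(-\partial_x\psi)$ there. The reverse inequality holds at a local maximum. So $h$ is a viscosity solution of $\partial_th=j(-\partial_xh)$ in the interior.

In particular, $\partial_th\geq0$ and $\partial_th+v\partial_xh\leq j^\ast(v)$ almost everywhere. Integrating along almost every line of speed $v$ and using continuity, we obtain \eqref{eq:Lax}. For \eqref{eq:HL}, Lemma \ref{lem:speed} lets us work on $\Z$. On the whole line, the Lipschitz viscosity solution with given initial data is unique \cite{Is}, and it is given by the Hopf--Lax formula \cite[Section 10.3]{Ev}. Speeds outside $[j'(1),j'(0)]$ are not needed, since $-1\leq\partial_xh(0,\cdot)\leq0$.
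\end{proof}

If $y$ is a minimizer in \eqref{eq:HL}, the segment from $(0,y)$ to $(t,x)$ is a \textbf{characteristic}. We use two standard facts. First, characteristics do not cross. Otherwise, switching from one to the other gives a minimizing path with a corner, which contradicts the strict convexity of $j^\ast$. Second, wherever $\partial_xh(t,x)$ exists, differentiating \eqref{eq:HL} gives $j'(-\partial_xh(t,x))=(x-y)/t$.

\subsection{Flat regions have small entropy}

We say that $H$ is \textbf{$(u,\delta,K)$-flat} around $X$ at scale $T$ if $X$ has distance at least $KT$ from the ends, and
\[
 |H(y)-H(X)+u(y-X)|\leq\delta T\qquad\text{for all }|y-X|\leq KT .
\]

\begin{lem}\label{lem:flat}
Fix $K\geq1$ and $\gamma\in(0,1)$. Let $1/\delta$ be a sufficiently large integer. For $u\in[0,1]$, let $r$ be a closest point to $u$ in $\{\delta,2\delta,\dots,1-\delta\}$. If $T$ is large and $H_0$ is $(u,\delta,K+5V)$-flat around $X$ at scale $T$, then with $I=[X-KT,X+KT]$,
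\[
 \frac1{\gamma T}\int_0^{\gamma T}\max\big\{\P(\eta_s|_I\in A)\colon A\subseteq\{0,1\}^I,\ \nu_r(A)\leq e^{-\gamma T}\big\}\,ds\leq\gamma .
\]
\end{lem}

\begin{proof}
There are finitely many values of $r$, so we may fix one. Shift $X$ and $H_0(X)$ to zero, and pass to the closed process of radius $(K+4V)T$. By Lemma \ref{lem:compare}, there is a constant $C_0=C_0(K)$ such that for each fixed $t/T\in(0,1]$ and $|n|\leq(K+1)T$, with high probability,
\[
 |H_t(n-1)+rn-j(r)t|\leq C_0\delta T .
\]
Apply Proposition \ref{prop:entropy} with $S=s_r$, $Q=q_r$ and $w=\chi(x)W(z+rx-j(r)t)$. Here $\chi\geq0$ equals $1$ on $[-K,K]$ and is supported in $(-K-1,K+1)$. The function $W$ is non-increasing with values in $[0,3C_0\delta]$, and $W'=-1$ on $[-C_0\delta,C_0\delta]$. The integrand is $\chi'Wq_r+\chi W'B_r$. Since $\Phi(T)\geq0$ and $s_r\leq\log(1/\delta)$, we obtain
\[
 \frac1{T^2}\int_0^T\sum_{n\in I}\E B_r(\phi_n)\,dt\leq C\delta\log(1/\delta)+o(1).
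\]
By convexity, $s_r(v)\leq C\log(1/\delta)|v-r|$. Hence \eqref{eq:B} and Jensen's inequality give
\[
 \frac1{T^2}\int_0^T\sum_{n\in I}\E s_r(\phi_n)\,dt\leq e(\delta)+o(1),
\]
where $e(\delta)\to0$ as $\delta\to0$. By the chain rule and convexity, the inner sum bounds the relative entropy $\mathcal H_t$ of $\eta_t|_I$ with respect to $\nu_r$. The entropy inequality gives $\P(\eta_t|_I\in A)\leq(\mathcal H_t+\log2)/(\gamma T)$ for the sets $A$ in question. The average in the lemma is therefore at most $e(\delta)/\gamma^2+o(1)$.
\end{proof}

\section{The first disagreement follows characteristics}\label{sec:info}

The goal of this section is Proposition \ref{prop:key}. It says that wherever the height is lower than the data to the right of $X$ can explain, the two copies can be coupled to agree up to that point. We first treat Bernoulli backgrounds, then flat ones, and finally arbitrary ones.

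\subsection{Propagation of information in a Bernoulli background}

In this subsection, $\cL$ is the half-line generator, acting on bounded local functions of $(H(0),\eta(1),\eta(2),\dots)$. Fix $r\in(0,1)$, and let $\Pi_n$ integrate out the sites to the right of $n$ with respect to $\nu_r$. On functions of $H|_{[0,L]}$, the operator $\Pi_L\cL$ generates an open lattice gas with a particular mechanism at $L$. Let $(P_t)$ be its semigroup.

\begin{lem}\label{lem:L2}
There is a constant $K_1\geq3V$ such that for each $\gamma\in(0,1)$, the following holds for some $c_\gamma>0$ and all large $t$, uniformly in $r\in(0,1)$. Let $m\geq2R$ and $m+K_1t\leq n\leq L\leq m+4K_1t$. Let $\pi_0$ be deterministic on $[0,m]$ and equal to $\nu_r$ on $(m,L]$. If $F$ is a function of $H|_{[0,n]}$ with $|F|\leq1$, and $n'\geq n-(j'(r)-2\gamma)t$, then
\[
 \pi_0\big[(P_tF-\Pi_{n'}P_tF)^2\big]\leq e^{-c_\gamma t}.
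\]
\end{lem}

\begin{proof}
Set $\ell=2R$ and $\pi_s=\pi_0P_s$.

\emph{Step 1: commutators.} Let $k\geq 2R$. For $x>k$, the exchange at $x$ preserves the measure integrated by $\Pi_k$. Hence (A2) gives
\[
 \Pi_k\sum_{x>k}\rate_x\nabla_xf=\Pi_k\big[(\nu_r[\omega]-\omega_{k+1})f\big].
\]
The left mechanism and the bonds $x\leq k-R$ commute with $\Pi_k$. Therefore
\[
 [\cL,\Pi_k]f=\sum_{k-R<x\leq k}[\rate_x\nabla_x,\Pi_k]f+\Pi_k\big[(\omega_{k+1}-\nu_r[\omega])f\big].
\]
This operator acts only on the sites to the right of $k-\ell$. It is bounded in the supremum norm and in $L^2(\nu_r)$, uniformly in $k$ and $r$. The same formulas show that
\begin{equation}\label{eq:band}
 \cL\Pi_k=\Pi_{k+\ell}\cL\Pi_k,\qquad\Pi_k\cL=\Pi_k\cL\Pi_{k+\ell}.
\end{equation}

\emph{Step 2: the law stays a product on the right.} Let $u_k(s)=\sup_{|f|\leq1}|\pi_s[f-\Pi_kf]|$. For $m+\ell\leq k\leq L$, Duhamel's formula gives
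\[
 \pi_s[\Pi_kf-f]=\int_0^s\pi_{s'}\big[\Pi_L[\cL,\Pi_k]P_{s-s'}f\big]\,ds'.
\]
By \eqref{eq:band}, $\Pi_{k-\ell}[\cL,\Pi_k]=0$. Hence $u_k(s)\leq C\int_0^su_{k-\ell}$, and $u_{m+i\ell}(s)\leq2(Cs)^i/i!$. So there is a constant $K_0$ such that for $n_0=m+K_0t$,
\begin{equation}\label{eq:product}
 u_{n_0}(s)\leq e^{-t}\qquad\text{for all }s\leq t .
\end{equation}
We set $K_1=K_0+3V$ and $n_1=n_0+\ell$.

\emph{Step 3: the velocity operator.} Let $D_0=\Pi_{n_1}$, and let $D_k=\Pi_{n_1+k}-\Pi_{n_1+k-1}$ for $k\geq1$. For $k<l$, we have $D_l\cL D_k=D_l[\cL,\Pi_{n_1+k}]D_k$ and $D_k\cL D_l=-D_k[\cL,\Pi_{n_1+k}]D_l$. These blocks are thus uniformly bounded and act only on the sites to the right of $n_0$. By \eqref{eq:band}, they vanish if $l-k>\ell$.

Fix $H|_{[0,n_0]}$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu_r)$ on the remaining sites. Then
\[
 \mathcal V:=\sum_{k,l}(l-k)D_k\cL D_l
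\]
is a bounded operator. Write $\cE(g)=\sum_{x>n_0}\|\nabla_xg\|^2$ and $g^0=\Pi_{n_1+2\ell}g$. We claim that for local $g$,
\begin{equation}\label{eq:Mourre}
 \langle g,\mathcal Vg\rangle\geq(j'(r)-\gamma/2)\|g\|^2-C_\gamma\big(\cE(g)+\|g^0\|^2\big).
\end{equation}
Expand $g=\sum_A\hat g(A)\chi_A$ in the orthonormal basis $\chi_A=\prod_{x\in A}\chi_x$, where $\chi_x=(\eta(x)-r)/\sqrt{r(1-r)}$. Exchanges permute this basis. Keeping only those that move the largest element of $A$, we get
\begin{equation}\label{eq:Dir}
 \cE(g)\geq\sum_B\sum_{x>\max B}\big(\hat g(B\cup\{x+1\})-\hat g(B\cup\{x\})\big)^2 ,
\end{equation}
with $\max\emptyset:=n_0$. Split $g-g^0=g^1+g^2$, where $g^1$ collects the sets whose two largest elements are within distance $2\ell$. Compare each coefficient of $g^1$ with the $k$ coefficients obtained by moving the largest element by $1,\dots,k$ sites to the right. By \eqref{eq:Dir} and the Cauchy--Schwarz inequality,
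\begin{equation}\label{eq:Hardy}
 \|g^1\|^2\leq\frac{4\ell}{k}\|g\|^2+4\ell k\,\cE(g)\qquad\text{for all }k\geq1.
\end{equation}

Next, write $g^2=\sum_{B,x}a(B,x)\chi_B\chi_x$, where $a(B,x)=0$ unless $x>\max(n_1,\max B)+2\ell$. Consider two such terms $(B,x)$ and $(B',y)$ with $0<|x-y|\leq\ell$. No exchange involves both $B'$ and $y$, so $\cL(\chi_{B'}\chi_y)=\chi_y\cL\chi_{B'}+\chi_{B'}\cL\chi_y$. The function $\chi_B\cL\chi_{B'}$ depends only on sites to the left of $\min(x,y)$, and $\cL\chi_y$ does not depend on the sites of $B\cup B'$. Hence
\[
 \langle\chi_B\chi_x,\cL(\chi_{B'}\chi_y)\rangle=\mathbf 1_{\{B=B'\}}\,p(y-x),\qquad p(y-x):=\langle\chi_x,\cL\chi_y\rangle .
\]
We have $\cL\eta(y)=f_{y-1}-f_y$ for $f=\rate\cdot(\eta(0)-\eta(1))$. Summation by parts gives
\[
 \sum_ii\,p(i)=\frac1{r(1-r)}\sum_i\mathrm{Cov}_{\nu_r}(\eta(0),f_i)=j'(r).
\]
By \eqref{eq:Dir}, $\sum_{B,x}(a(B,x+1)-a(B,x))^2\leq2\cE(g)+2\|g^0+g^1\|^2$. The last term accounts for the first $x$ at which $a(B,x)$ may be non-zero. It follows that
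\[
 \langle g^2,\mathcal Vg^2\rangle=\sum_{B,x,i}i\,p(i)\,a(B,x)a(B,x+i)=j'(r)\|g^2\|^2+O\Big(\|g\|\big(\cE(g)^{1/2}+\|g^0+g^1\|\big)\Big).
\]
As $\mathcal V$ is bounded, the same estimate holds with $g$ in place of $g^2$. Young's inequality and \eqref{eq:Hardy} with $k$ large now give \eqref{eq:Mourre}. No constant depends on $r$.

\emph{Step 4: exponential weights.} Let $\sigma=j'(r)-\gamma$. For small $\theta>0$, set
\[
 \Theta=\sum_ke^{\theta k}D_k,\qquad g_s=e^{-\theta\sigma s}\,\Theta P_{t-s}F .
\]
Then $(\partial_s+\Pi_L\cL)g_s=-\theta\sigma g_s+\Pi_L\mathcal Rg_s$, where
\[
 \mathcal R=\cL-\Theta\cL\Theta^{-1}=\sum_{k,l}(1-e^{\theta(k-l)})D_k\cL D_l=\theta\mathcal V+O(\theta^2)
\]
in operator norm. Keeping only the bonds $x>n_0$ in the carr\'e du champ, we find
\[
 \frac{d}{ds}\pi_s\big[|g_s|^2\big]\geq\pi_s\Big[\Pi_L\Big(\sum_{x>n_0}\rate_x|\nabla_xg_s|^2+2g_s\mathcal Rg_s-2\theta\sigma|g_s|^2\Big)\Big].
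\]
The integrand is bounded by $Ct^3e^{C\theta t}$. By \eqref{eq:product}, for small $\theta$ and large $t$ we may replace $\pi_s$ by $\pi_s\Pi_{n_0}$ at a cost of at most $1$. Given $H|_{[0,n_0]}$, assumption (A1) and \eqref{eq:Mourre} then bound the mean of the integrand from below by
\[
 (c-2\theta C_\gamma)\cE(g_s)+(\theta\gamma-C\theta^2)\|g_s\|^2-2\theta C_\gamma\|g_s^0\|^2 .
\]
Fix $\theta=\theta(\gamma)$ so small that the first two terms are non-negative. Note that $|g_s^0|\leq Ce^{\theta|\sigma|t}$ and $|g_t|\leq Ce^{\theta(n-n_1-\sigma t)}$. Integrating over $s$, we arrive at
\[
 e^{2\theta(n'-n_1)}\pi_0\big[(P_tF-\Pi_{n'}P_tF)^2\big]\leq\pi_0\big[|g_0|^2\big]\leq Ce^{2\theta(n-n_1-\sigma t)}+Cte^{2\theta|\sigma|t}.
\]
Since $n'\geq n-\sigma t+\gamma t$ and $n'-n_1\geq(|\sigma|+1)t$, the lemma follows.
\end{proof}

\subsection{Flat backgrounds}

We now combine the exponential gain of Lemma \ref{lem:L2} with the small entropy from Lemma \ref{lem:flat}. Let $K_2=K_1+7V$.

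\begin{lem}\label{lem:step}
For every $\gamma\in(0,1)$, there is $\delta>0$ such that the following holds for all large $T$ and all $u\in[0,1]$. If two initial height functions agree on $[0,X]$, and both are $(u,\delta,K_2)$-flat around $X$ at scale $T$, then
\[
 d_T\big(X+(j'(u)-\gamma)T\big)\leq\gamma .
\]
\end{lem}

\begin{proof}
Let $c_1=c_{\gamma/8}$ be the constant from Lemma \ref{lem:L2}, and set $\gamma_1=\min(\gamma,c_1)/(10V)$. Take $\delta$ and $r$ from Lemma \ref{lem:flat} with $K=K_1+2V$ and $\gamma_1$, where $\delta$ is so small that $|j'(r)-j'(u)|\leq\gamma/4$. There is a time $s\leq\gamma_1T$ at which the maximum in that lemma is at most $2\gamma_1$ for both copies. Set
\begin{gather*}
 t=T-s,\qquad m=X-(K_1+V)T,\qquad L=X+2VT,\\
 n=X+(j'(u)-\gamma)T,\qquad n'=X-V\gamma_1T .
\end{gather*}
These values satisfy the hypotheses of Lemma \ref{lem:L2} with $\gamma/8$ in place of $\gamma$.

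Let $F$ be a function of $H|_{[0,n]}$ with $|F|\leq1$, and let $G=P_tF$. By Lemma \ref{lem:speed},
\[
 \E F(H^i_T)=\E G(H^i_s)+o(1),\qquad\E\,\Pi_{n'}G(H^1_s)=\E\,\Pi_{n'}G(H^2_s)+o(1).
\]
It remains to bound the probability that $H^i_s$ lies in the set $\mathcal B=\{|G-\Pi_{n'}G|>\gamma_1\}$. For each value of $H|_{[0,m]}$, the corresponding section of $\mathcal B$ has $\nu_r$-measure at most $\gamma_1^{-2}e^{-c_1T/2}$. Let $m'=m-3V\gamma_1T$. For a value $\xi$ of $H|_{[0,m']}$, let $A(\xi)$ be the union of these sections over all extensions of $\xi$ to $[0,m]$. Then
\[
 \nu_r(A(\xi))\leq2^{3V\gamma_1T}\gamma_1^{-2}e^{-c_1T/2}\leq e^{-\gamma_1T}.
\]
By Lemma \ref{lem:speed}, the variables $H^i_s|_{[0,m']}$ and $\eta^i_s|_{(m,L]}$ are independent up to $o(1)$ in total variation. Hence $\P(H^i_s\in\mathcal B)\leq2\gamma_1+o(1)$ by the choice of $s$. Altogether, $|\E F(H^1_T)-\E F(H^2_T)|\leq10\gamma_1+o(1)$, uniformly in $F$.
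\end{proof}

\subsection{Arbitrary backgrounds}

\begin{prop}\label{prop:key}
Fix $r\in(0,1)$ and $\delta_0>0$, and let $T$ be large. Consider two initial height functions whose first disagreement $X$ has distance at least $20VT$ from the ends, and set
\[
 m=\min_{i=1,2}\ \min_{X\leq y\leq X+6VT}\big(H^i_0(y)+ry\big).
\]
Then for every $x$ with $|x-X|\leq4VT$, either $d_T(x)\leq\delta_0$, or
\[
 \P\big(H^i_T(x)+rx<m+(j(r)-\delta_0)T\big)\leq\delta_0\qquad\text{for }i=1,2.
\]
\end{prop}

\begin{proof}
Suppose that both alternatives fail along a sequence $T\to\infty$. Center space at $X$ and both heights at $H^1_0(X)$, and rescale by $T$. Along a subsequence, the initial profiles converge to functions $h^1_0,h^2_0$ which agree to the left of $0$, while $x$ and $m$ converge to some $\bar x$ and $\bar m$. By Proposition \ref{prop:HL}, the rescaled heights converge in probability, uniformly on $[0,1]\times[-10V,10V]$, to the functions $h^1,h^2$ given by \eqref{eq:HL}. We will show that $d_T(x)\to0$, which is a contradiction.

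\emph{Step 1: a common characteristic.} Since the second alternative fails, there is $b\in(0,\frac13)$ such that $x'=\bar x+3b$ satisfies
\[
 \min_ih^i(1,x')+rx'<\bar m+j(r).
\]
Choose the minimizing index $i$ and a minimizer $y$ in \eqref{eq:HL}, and put $v=x'-y$. From $j^\ast(v)\geq j(r)-rv$, we get $h^i_0(y)+ry<\bar m$. As $y\leq6V$, this forces $y<0$. Hence $t\mapsto y+vt$ is a characteristic for both copies. At points to its left, all minimizers are at most $y$, so $h^1=h^2=:h$ there. Let $y(t,z)$ be the largest minimizer at $(t,z)$.

Fix $t_0\in(0,1)$ with $2Vt_0<|y|$, and set
\[
 v'=v-2b,\qquad b_0=bt_0/2,\qquad\xi(t)=y+v't+2b_0 .
\]
The tube $\{t_0\leq t\leq1,\ |z-\xi(t)|\leq b_0\}$ lies strictly to the left of our characteristic. Hence every characteristic ending in the tube has speed at least
\begin{equation}\label{eq:margin}
 (z-y)/t\geq v'+b_0 .
\end{equation}

\emph{Step 2: a moving marker.} Let $\gamma\in(0,b_0)$, and take $\delta$ from Lemma \ref{lem:step}. Divide $[t_0,1]$ into steps of a small length $\tau$, with endpoints $t_k$ and with $K_2\tau\leq b_0/2$. Use the maximal agreement coupling on $[0,t_0T]$, and then in each step. We define markers $\xi_k$ such that with high probability, the copies agree up to the rescaled position $\xi_k$ at time $t_kT$. By \eqref{eq:tail} and the choice of $t_0$, we can start with $\xi_0=\xi(t_0)$.

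Call step $k$ \emph{regular} if $\partial_zh(t_k,\cdot)$ oscillates by at most $\delta/(2K_2)$ on $[\xi_k-K_2\tau,\xi_k+K_2\tau]$. If the step is regular, and at its end the copies agree up to $\xi_k+v'\tau$, we let this position be $\xi_{k+1}$. Otherwise we set $\xi_{k+1}=\xi_k-V\tau$, which is justified by \eqref{eq:tail}. The lag $\xi(t_k)-\xi_k$ is unchanged in the first case, and it increases by at most $2V\tau$ in the second. We stop if the lag exceeds $b_0/2$. Until then, all windows lie in the tube.

With high probability, both height functions are within $\delta\tau T/4$ of their limits at all times $t_kT$. In a regular step, they are then $(u,\delta,K_2)$-flat at scale $\tau T$ around the marker. By \eqref{eq:margin}, we may take $u$ with $j'(u)\geq v'+b_0$. So Lemma \ref{lem:step} shows that such a step increases the lag with conditional probability at most $\gamma$.

\emph{Step 3: few steps are irregular.} Let
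\[
 I_k=\big[y(t_k,\xi_k-K_2\tau),\,y(t_k,\xi_k+K_2\tau)\big].
\]
Recall that $j'(-\partial_zh)=(z-y(t,z))/t$, and that the inverse of $j'$ is uniformly continuous. Hence there is $\delta'>0$, independent of $\tau$, such that $|I_k|\geq\delta'$ for every irregular step once $\tau$ is small.

Let $l-k>2K_2/b_0$. We have $\xi_l\leq\xi_k+v'(l-k)\tau$. By \eqref{eq:margin}, every characteristic ending at $(t_l,\xi_l+K_2\tau)$ is therefore strictly to the left of $\xi_k-K_2\tau$ at time $t_k$. Since characteristics do not cross, $\max I_l\leq\min I_k$. All the intervals $I_k$ lie in a bounded set. The number of irregular steps is thus at most a deterministic constant $C_1$ which does not depend on $\tau$.

The expected final lag is at most $2V(\gamma+C_1\tau)+o(1)$. If the lag stays below $b_0/2$, the final marker is at least $x'-2b>\bar x$. Markov's inequality gives
\[
 \limsup_{T\to\infty}d_T(x)\leq4V(\gamma+C_1\tau)/b_0 .
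\]
We let $\tau\to0$ and then $\gamma\to0$.
\end{proof}

\section{A Lyapunov function and the capacity of a boundary}\label{sec:capacity}

The definition of the capacity gives an upper bound on the inflow at once. The main result of this section, Proposition \ref{prop:barrier}, is the matching lower bound.

\begin{lem}\label{lem:inflow}
We have $0\leq\kL\leq j(\rho_\ast)$. For every $\delta>0$ and $N\geq2VT$, with high probability $J_T\leq(\kL+\delta)T$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:Lax} with $x=y=0$, together with \eqref{eq:moment}. For the second, we may take $N=\infty$. The half-line process is Feller, so all limit points of time averages of its laws are stationary. Hence $\E J_s\leq(\kL+\delta/2)s$ for some fixed $s$ and all initial conditions. The increments of $J$ over consecutive intervals of length $s$ have at most this conditional mean, and they have bounded variance. Chebyshev's inequality for the associated martingale concludes the proof.
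\end{proof}

\subsection{The Lyapunov function}

Fix $r\in(0,1)$. We say that the \textbf{growth bound} holds at $x$ with rate $\beta$ if for every $\delta>0$, with high probability,
\begin{equation}\label{eq:growth}
 H_T(x)+rx\geq\min_{|y-x|\leq3VT}\big(H_0(y)+ry\big)+(\beta-\delta)T .
\end{equation}
By Lemma \ref{lem:compare}, it holds with rate $j(r)$ at distance at least $3VT$ from the ends. For $\theta>0$, set
\[
 Y_t(x)=e^{-\theta(H_t(x)+rx)},\qquad\cY_t=\sum_{x\geq X_t}\big(Y^1_t(x)+Y^2_t(x)\big).
\]
The second quantity refers to a pair of copies with first disagreement $X_t$.

\begin{lem}\label{lem:Lyap}
Let $\delta>0$ and $\beta\leq j(r)$. Consider either the half-line process or the systems with $20VT\leq N<\infty$, and assume that the growth bound holds with rate $\beta$ at all $x\geq3VT$. Then there are $T,\theta,b>0$, independent of $N$, such that with $\lambda=e^{-\theta(\beta-\delta)T}$,
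\begin{equation}\label{eq:one}
 \E\sum_xY_T(x)\leq\lambda\sum_xY_0(x)+bY_0(0).
\end{equation}
Under the maximal agreement coupling, we always have $\E\cY_T\leq b\cY_0$, and
\begin{equation}\label{eq:two}
 \E\cY_T\leq\lambda\cY_0\quad\text{if $X_0$ has distance at least $20VT$ from the ends.}
\end{equation}
The same holds if each $Y_T(x)$ is multiplied by the factor $e^{\theta J_T}$ of its own copy, and $\beta$ is replaced by $\beta-\kL$ in $\lambda$.
\end{lem}

\begin{proof}
We take $\theta=A/T$, where $A\geq1$ is fixed first and $T$ is then taken large. We start with \eqref{eq:two}. For $x\geq X_0-4VT$, let $\bar Y(x)$ be the maximum of $Y^i_0(y)$ over $i=1,2$ and $y\geq X_0$ with $|y-x|\leq10VT$. With high probability,
\[
 Y^i_T(x)\mathbf 1_{\{x\geq X_T\}}\leq e^{-A(\beta-\delta/2)}\bar Y(x).
\]
For $x>X_0+4VT$, this is \eqref{eq:growth}. For the other values of $x$, it follows from Proposition \ref{prop:key} and Lemma \ref{lem:agree}. By \eqref{eq:moment} and the Cauchy--Schwarz inequality, the exceptional event contributes $o(1)\bar Y(x)$ to the expectation.

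Since $\log Y^i_0$ is $\theta$-Lipschitz, $\bar Y(x)$ is at most $C\theta$ times the sum of $Y^1_0(y)+Y^2_0(y)$ over $y\geq X_0$ with $|y-x|\leq11VT$. Thus $\sum_x\bar Y(x)\leq C_0A\cY_0$, where $C_0$ does not depend on $A$. By \eqref{eq:moment} and \eqref{eq:tail}, the sites $x=X_0-d$ with $d>4VT$ contribute at most
\[
 e^{CA}\cY_0\sum_{d>4VT}e^{\theta d-d/(2V)}=o(1)\cY_0 .
\]
Hence $\E\cY_T\leq(C_0Ae^{-A(\beta-\delta/2)}+o(1))\cY_0$. This gives \eqref{eq:two} once $C_0A<e^{A\delta/2}$.

The bound $\E\cY_T\leq b\cY_0$ follows in the same way from \eqref{eq:moment} and \eqref{eq:tail} alone. For \eqref{eq:one}, we use \eqref{eq:growth} as above for $x\geq3VT$, and \eqref{eq:moment} for $x<3VT$. Finally, by Lemma \ref{lem:inflow}, the factor $e^{\theta J_T}$ is at most $e^{A(\kL+\delta/4)}$ with high probability. Its moments are bounded by \eqref{eq:moment}. So the last assertion follows by the same proof with a larger $A$.
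\end{proof}

\subsection{A boundary that is not jammed works at full capacity}

The idea of the next lemma is as follows. Any finite pattern near the boundary can be completed to a configuration whose long-run inflow is $\kL$. The original process can be coupled to follow this faster copy near the boundary, while \eqref{eq:two} controls everything beyond their first disagreement.

\begin{lem}\label{lem:full}
Consider the half-line process, and let $\rho_+(\kL)<r<1$ and $\delta>0$. If $H_0(y)+ry\geq0$ for all $y$, then $H_t(0)\geq(j(r)-3\delta)t$ with high probability as $t\to\infty$.
\end{lem}

\begin{proof}
Note that $j(r)<\kL$. Fix $T,\theta,\lambda$ from Lemma \ref{lem:Lyap} with $\beta=j(r)$, and let $\lambda_1=\lambda e^{\theta\delta T}$. Set
\[
 Z(\eta)=\sum_{x\geq0}e^{\theta(M(x)-rx)}\geq1,\qquad U_k=\sum_xY_{kT}(x)=e^{-\theta H_{kT}(0)}Z(\eta_{kT}).
\]

\emph{Step 1: a fast stationary measure.} The maximum defining $\kL$ is attained at an extremal stationary measure $\pi$. The process started from $\pi$ is ergodic, so $J_t/t\to\kL$ almost surely. We claim that
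\begin{equation}\label{eq:density}
 \limsup_{x\to\infty}M(x)/x\leq\rho_+(\kL)\qquad\pi\text{-almost surely}.
\end{equation}
Indeed, take a configuration from which $J_t/t\to\kL$ almost surely. Suppose that $M(x_n)\geq r'x_n$ for some $r'\in(\rho_+(\kL),1)$ and $x_n\to\infty$. A scaling limit along the scales $x_n$ then has $h(t,0)=\kL t$ and $h(0,1)\leq-r'$. At $t=1/|j'(r')|$, inequality \eqref{eq:Lax} gives $h(t,0)\leq j(r')t<\kL t$, a contradiction.

In particular, $Z$ is finite $\pi$-almost surely. By stationarity, for every initial law which is absolutely continuous with respect to $\pi$, and with $H_0(0)=0$,
\begin{equation}\label{eq:fast}
 \P(U_m\leq\lambda^m)\to1\qquad\text{as }m\to\infty .
\end{equation}

\emph{Step 2: completing a pattern.} For every $K$, there is $K'$ such that for all $n$ and all $\zeta$ with $Z(\zeta)\leq K$,
\begin{equation}\label{eq:seed}
 \pi\big(\eta=\zeta\text{ on }[1,n],\ Z(\eta)\leq K'\big)>0 .
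\end{equation}
To see this, start from a configuration satisfying \eqref{eq:density}, and let $n'>n$ be large. During one unit of time, force jumps to the right that empty $[1,n']$, and then force moves that write the pattern of $\zeta$ on $[1,n]$. Afterwards, the terms $x\leq n'$ contribute at most $K_3:=K+K/(1-e^{-\theta r})$ to $Z$. For $x>n'$, the value $M(x)$ has increased by at most $n$ plus the number of unforced rings of the bond $x$. By \eqref{eq:density}, these terms have total conditional mean at most $1$ if $n'$ is large. Since $\pi$ is stationary, \eqref{eq:seed} follows with $K'=K_3+2$.

\emph{Step 3: every delay is recovered.} We claim that for every $p>0$, there is $m$ such that for all initial conditions with $Z<\infty$,
\begin{equation}\label{eq:recover}
 \P\big(U_k\leq\lambda_1^kU_0\text{ for some }1\leq k\leq m\big)\geq1-3p .
\end{equation}
Iterating \eqref{eq:one} gives $\E U_k\leq(\lambda^k+C_k/Z(\eta_0))U_0$. By Markov's inequality, there are $k$ and $K$ such that $\P(U_k>\lambda_1^kU_0)\leq p$ whenever $Z(\eta_0)>K$.

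Now let $Z(\eta_0)\leq K$ and $H_0(0)=0$. Start a second copy with $H^2_0(0)=0$ from $\pi$, conditioned on the event in \eqref{eq:seed} for $\zeta=\eta_0$. Iterate the maximal agreement coupling in steps of length $T$. Let $\sigma$ be the first $k$ with $X_{kT}<20VT$ or $k=m$. By \eqref{eq:two}, $\lambda^{-k}\cY_{kT}$ is a supermartingale up to $\sigma$. So with probability at least $1-p$,
\[
 \cY_{\sigma T}\leq\lambda^\sigma(K+K')/p .
\]
If $X_{\sigma T}<20VT$, then $U^1_\sigma\leq C\cY_{\sigma T}$, because $\log Y^1$ is Lipschitz. Otherwise $\sigma=m$, and $U^1_m\leq\cY_{mT}+U^2_m$. Hence, if also $U^2_m\leq\lambda^m$, we get $U^1_\sigma\leq C_1\lambda^\sigma$, where $C_1$ does not depend on $n$ or $m$.

Choose $k_0$ with $C_1\lambda^{k_0}\leq\lambda_1^{k_0}$. Using \eqref{eq:tail}, choose $n$ so large that $X$ stays above $20VT$ for $k_0$ steps with probability at least $1-p$. There are finitely many patterns on $[1,n]$. So by \eqref{eq:fast}, we can finally choose $m\geq k_0$ such that $\P(U^2_m\leq\lambda^m)\geq1-p$ for all of them. As $U^1_0\geq1$, this proves \eqref{eq:recover}.

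\emph{Step 4: conclusion.} We use the covering argument from the proof of the ergodic theorem. Call $k$ \emph{bad} if $U_{k+l}>\lambda_1^lU_k$ for all $1\leq l\leq m$. By \eqref{eq:recover}, this has probability at most $3p$. By \eqref{eq:moment} and Jensen's inequality, $U_{k+1}/U_k$ and its inverse have bounded means. So $E_k=|\log(U_{k+1}/(\lambda_1U_k))|$ is bounded in $L^2$.

Start at $k=0$. Advance by one step if $k$ is bad or $k>n-m$, and otherwise by some $l\leq m$ with $U_{k+l}\leq\lambda_1^lU_k$. This gives
\[
 \log\frac{U_n}{\lambda_1^nU_0}\leq\sum_{k<n}E_k\mathbf 1_{\{k\text{ is bad, or }k>n-m\}}.
\]
The right-hand side has mean at most $C(n\sqrt p+m)$, where $C$ does not depend on $p$. As $p$ is arbitrary, $U_n\leq\lambda_1^ne^{\theta\delta nT/2}U_0$ with high probability as $n\to\infty$. Take $n=t/T$. By Lemma \ref{lem:speed}, we may empty the initial configuration beyond $Vt$, and then $U_0\leq Ct$. The lemma follows from $e^{-\theta H_{nT}(0)}\leq U_n$.
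\end{proof}

\begin{prop}\label{prop:barrier}
Let $r\in(0,1)$ and $N\geq20VT$. The growth bound holds with rate $\min(j(r),\kL)$ at all $x<3VT$, and with rate $\min(j(r),\kR)$ at all $x>N-3VT$.
\end{prop}

\begin{proof}
By symmetry, it suffices to treat $x<3VT$. Let $\beta=\min(j(r),\kL)$. By Lemma \ref{lem:speed}, we may pass to the half-line and empty the sites beyond $x+3VT$. Normalize the minimum in \eqref{eq:growth} to lie in $[0,1)$. Then $H_0(y)+ry\geq0$ for all $y$.

Every scaling limit with this normalization satisfies $h(t,0)\geq\beta t$. If $\kL=0$, this follows from the first inequality in \eqref{eq:Lax}. If $r>\rho_+(\kL)$, it is Lemma \ref{lem:full}. In the remaining case, we apply Lemma \ref{lem:full} with slopes $r'\downarrow\rho_+(\kL)$, noting that $r'\geq r$.

Let $m(t)=\inf_y(h(t,y)+ry)$ and $\tau=1/k$. We use \eqref{eq:local} for $y>3V\tau$, and the bound at $0$ for $y\leq3V\tau$. This gives
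\[
 m(t+\tau)\geq\min\big(m(t)+\beta\tau,\ \beta(t+\tau)-3V\tau\big).
\]
By induction, $m(1)\geq\beta-3V\tau$. We let $k\to\infty$.
\end{proof}

\section{Upper bound in the high and low density phase}\label{sec:upper}

\subsection{Macroscopic evolution on the segment}

We now take scaling limits with $T=N$, so that $h$ is defined on $[0,\infty)\times[0,1]$. For $r\in[0,1]$, set
\[
 m_r(t)=\min_{x\in[0,1]}\big(h(t,x)+rx\big).
\]

\begin{lem}\label{lem:macro}
Almost surely, every such scaling limit has the following properties.
\begin{itemize}
\item[(a)] $h(\cdot,0)$ grows at rate at most $\kL$, and $h(\cdot,1)$ grows at rate at most $\kR$.
\item[(b)] $m_r$ grows at rate at least $\min(j(r),\kL,\kR)$.
\item[(c)] On each time interval where $m_r<h(\cdot,0)$, the function $m_r$ grows at rate at least $\min(j(r),\kR)$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:inflow} and its symmetric version, Lemma \ref{lem:compare}, and Proposition \ref{prop:barrier} over time steps of length $\tau N$, with $\tau$ small and all parameters rational. By the Markov property and continuity, this gives (a) and (b). For (c), restrict to a compact time interval, on which $h(\cdot,0)-m_r\geq c>0$. For $x\leq3V\tau$, we then have $h(t+\tau,x)+rx\geq m_r(t)+c-C\tau$. So for small $\tau$, the growth bound near the left end is not needed.
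\end{proof}

By symmetry, we assume for the rest of this section that $\kL<\kR$. We set
\[
 \Delta=\kR-\kL,\qquad\rho_\pm=\rho_\pm(\kL),\qquad r=\rho_+(\kR)\in(0,1),\qquad t_1=(\rho_+-r)/\Delta .
\]
The upper bound has two stages. By time $t_1N$, no initial segment has density above $r$ on the macroscopic scale. After that, the Lyapunov function removes the disagreement within time $(r-\rho_-)N/\Delta$.

\begin{lem}\label{lem:stage}
Almost surely, every scaling limit satisfies $h(t_1,0)-h(t_1,x)\leq rx$ for all $x\in[0,1]$. Moreover, $h(t,0)-h(t,x)\to\rho_-x$ as $t\to\infty$, uniformly in $x$ and over all scaling limits.
\end{lem}

\begin{proof}
Normalize $h$ such that $m_{\rho_+}(0)=0$, and let $y$ attain this minimum. At time $s=y/|j'(\rho_+)|$, inequality \eqref{eq:Lax} gives $h(s,0)\leq\kL s$. Together with (a) and (b) of Lemma \ref{lem:macro}, this shows that
\begin{equation}\label{eq:left}
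 h(t,0)=\kL t\qquad\text{for all }t\geq1/|j'(\rho_+)| .
\end{equation}
By concavity, $\Delta\leq|j'(\rho_+)|(\rho_+-r)$. Hence \eqref{eq:left} applies at time $t_1$.

By (a) and (c), the gap $h(\cdot,0)-m_r\geq0$ decreases while it is positive. So once it reaches zero, it stays there. If it were positive on all of $[0,t_1]$, then (c) would give
\[
 m_r(t_1)\geq-(\rho_+-r)+\kR t_1=\kL t_1=h(t_1,0),
\]
a contradiction. This proves the first claim.

For $r'\in(\rho_-,\rho_\ast]$, the gap $h(\cdot,0)-m_{r'}$ is initially at most $1$. While positive, it decreases at rate at least $\min(j(r'),\kR)-\kL>0$. Hence $h(t,0)-h(t,x)\leq r'x$ for large $t$. Conversely, for large $t$, \eqref{eq:left} and \eqref{eq:Lax} along a line of speed $j'(\rho_-)$ from the left end give $h(t,x)\leq\kL t-\rho_-x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Start the process from $\mu_N$. The claim on the density follows from Lemma \ref{lem:stage}, stationarity and symmetry. For arbitrary capacities, Lemma \ref{lem:macro}(a) and Lemma \ref{lem:macro}(b) with slope $\rho_\ast$ give
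\[
 |h(t,0)-h(0,0)-\min(\kL,\kR)t|\leq1 .
\]
By \eqref{eq:moment}, we may take expectations. Letting $t\to\infty$ gives the limit of the current.

Finally, let $\nu_u$ with $u\leq\rho_\ast$ be stationary on the half-line. Its current is $j(u)$, so $\kL\geq j(u)$. Under $\nu_u$ with $H_0(0)=0$, the minimum of $H_0(y)+\rho_\ast y$ over $y\leq3VT$ is $o(T)$ in probability. Proposition \ref{prop:barrier} at $x=0$ with slope $\rho_\ast$ now gives $j(u)\geq\kL$.
\end{proof}

\subsection{Removing the disagreement}

For two configurations, let $X$ be the first site at which they differ, and set
\[
 \cZ=\sum_{x=X}^N\Big(e^{\theta(M^1(x)-rx)}+e^{\theta(M^2(x)-rx)}\Big).
\]
Thus $\cZ=0$ if and only if the two configurations are equal.

\begin{prop}\label{prop:contract}
For every $\delta\in(0,\Delta/4)$, there are $T,\theta,p>0$ such that the following holds for all large $N$. Any two copies of the open lattice gas can be coupled at the times $kT$ so that the value $\cZ_k$ of $\cZ$ at time $kT$ satisfies
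\[
 \E\cZ_k^p\leq2e^{-p\theta(\Delta-3\delta)kT}\cZ_0^p\qquad\text{for all }k\geq0 .
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:barrier}, Lemma \ref{lem:Lyap} applies with $\beta=j(r)=\kR$. We use its last assertion, with $\lambda=e^{-\theta(\Delta-\delta)T}$, and we put $\lambda_1=e^{-\theta(\Delta-2\delta)T}$. At the start of each step, normalize $H^1(0)=H^2(0)=0$. Then $\cZ=\cY_0$, and the value $\cZ'$ after the step is at most $\cY_T$ with the factors $e^{\theta J_T}$ included.

Call a pair of distinct configurations \emph{left} if $X<20VT$, \emph{right} if $X>N-20VT$, and \emph{central} otherwise. For left pairs, we have $\cZ\geq c$, and \eqref{eq:one} gives $\E\cZ'\leq\lambda\cZ+C$ under any coupling. Choose $K$ such that this bound is at most $\lambda_1\cZ$ whenever $\cZ>K$. Let $\mathcal S$ be the set of left pairs with $\cZ\leq K$. From $\mathcal S$, we run the copies independently for one step. From all other pairs, we use the maximal agreement coupling. Equal configurations then remain equal.

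Write $\Xi=\cZ'/\cZ$. There is a constant $b$ such that $\E\Xi\leq b$ for all distinct pairs. For central pairs, and for left pairs outside $\mathcal S$, we have $\E\Xi\leq\lambda_1$. We now treat the two remaining cases.

\emph{Right pairs.} In each copy, force TASEP moves that empty the window $[X,N]$. Use common clocks for the updates that do not involve this window. The height functions then agree at time $T$. Hence $\P(\Xi=0)\geq c_1$ under the maximal agreement coupling, where $c_1>0$ does not depend on $N$.

\emph{Pairs in $\mathcal S$.} We claim that with probability at least $c_2>0$, the pair never returns to $\mathcal S$. Both copies satisfy $M(x)\leq rx+C$ for all $x$. So for any fixed $n>20VT$, both have $n$ holes in $[1,(n+C)/(1-r)]$. With a probability depending on $n$ but not on $N$, we can force jumps to the right that empty $[1,n]$ in both copies. Such jumps do not increase any $M(x)$. Hence the conditional mean of $\cZ'$ is at most a constant $C_1$ which does not depend on $n$. With conditional probability at least $\frac12$, we thus reach a pair with $X>n$ and $\cZ\leq2C_1$.

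From there, run the chain as long as it is central. During this time, $\lambda^{-k}\cZ_k$ is a supermartingale by \eqref{eq:two}. As $\cZ\geq c$ for left pairs, the probability of ending at a left pair after at least $k_0$ steps is at most $2C_1\lambda^{k_0}/c$. Choose $k_0$ such that this is at most $\frac14$. By \eqref{eq:tail}, we can then choose $n$ such that the probability of ending at a left pair earlier is also at most $\frac14$. In all other cases, the pair stays central forever, becomes equal, or becomes right. A right pair becomes equal with probability at least $c_1$. This proves the claim.

\emph{A corrected Lyapunov function.} Let $u$ be the probability that the pair chain visits $\mathcal S$ at some step $k\geq0$, as a function of its starting point. Let $u'$ be the value of $u$ after one step. Then $\E u'=u$ outside $\mathcal S$, and $\E u'\leq u-c_2$ in $\mathcal S$. For $a,p\in(0,1)$, consider $\mathcal W=\cZ^p(1+au)$. Since $\Xi^p-1\leq p\,\Xi$,
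\[
 \E\big[\Xi^p(1+au')\big]\leq1+a\E u'+\E[\Xi^p-1]+apb .
\]
The term $\E[\Xi^p-1]$ is at most $pb$ in $\mathcal S$, and at most $pb-c_1$ for right pairs. Otherwise it is at most $\lambda_1^p-1$, by Jensen's inequality. If $p$ is small given $a$, we get in all cases
\[
 \E\big[\Xi^p(1+au')\big]\leq1+au-(1-\lambda_1^p-apb).
\]
As $p\to0$, we have $(1-\lambda_1^p)/p\to\theta(\Delta-2\delta)T$. Choosing first $a$ and then $p$ small, we conclude that
\[
 \E\mathcal W'\leq\Big(1-\frac{1-\lambda_1^p-apb}{1+a}\Big)\mathcal W\leq e^{-p\theta(\Delta-3\delta)T}\,\mathcal W .
\]
Since $\cZ^p\leq\mathcal W\leq2\cZ^p$, the proposition follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:cutoff}]
Fix $\delta\in(0,\Delta/4)$. Start the first copy from any configuration and the second from $\mu_N$, and run them independently until time $t_1N$. By Lemma \ref{lem:stage}, with high probability both then satisfy $M(x)\leq rx+\delta N$ for all $x$. On this event, $\cZ\leq2Ne^{\theta\delta N}$.

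Now run the coupling of Proposition \ref{prop:contract} for $k$ steps, where
\[
 kT=\frac{r-\rho_-+3\delta}{\Delta-3\delta}\,N .
\]
By Markov's inequality, $\cZ_k<e^{-\theta(r-\rho_-+\delta)N}$ with high probability. The second copy is stationary, so Theorem \ref{thm:phase} gives $M^2(N)\geq(\rho_--\delta)N$ with high probability. If the copies still differed, the term $x=N$ alone would violate the bound on $\cZ_k$. Hence they are equal with high probability. Letting $\delta\to0$, we obtain
\[
 \limsup_{N\to\infty}\frac{\tmix(\varepsilon)}N\leq t_1+\frac{r-\rho_-}{\Delta}=\frac{\rho_+-\rho_-}{\Delta}.
\]

For the eigenvalues, note that $e^{-CN}\leq\cZ\leq e^{CN}$ for all distinct pairs. By Proposition \ref{prop:contract}, two copies differ at time $kT$ with probability at most $e^{CN-ck}$. An eigenfunction with eigenvalue $z\neq0$ is not constant. Evaluating it along the coupling and letting $k\to\infty$, we get $\operatorname{Re}z\leq-c/T$ for all large $N$. The finitely many other values of $N$ are covered by irreducibility.
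\end{proof}

\section{Lower bounds and the open ASEP}\label{sec:lower}

Both lower bounds use the total number of particles. Its scaling limit at time $tN$ is the \textbf{mass} $h(t,0)-h(t,1)$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:cutoff}]
We keep the notation of Section \ref{sec:upper}. Choose initial conditions with $h(0,x)=-\rho_+x$. By Lemma \ref{lem:macro},
\[
 h(t,0)\geq m_{\rho_+}(t)\geq\kL t,\qquad h(t,1)\leq-\rho_++\kR t .
\]
So the mass is at least $\rho_+-\Delta t$, which exceeds $\rho_-$ for $t<(\rho_+-\rho_-)/\Delta$. Under $\mu_N$, the mass concentrates at $\rho_-$ by Theorem \ref{thm:phase}. Hence the total variation distance at time $tN$ tends to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
Let $\kappa=\kL=\kR$, and fix $t>0$. It suffices to find infinitely many initial profiles whose masses at time $t$ are deterministic and distinct. Indeed, any $k$ of them give $k$ disjoint events, one of which has $\mu_N$-probability at most $1/k$. The worst-case distance at time $tN$ then tends to one.

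If $\kappa<j(\rho_\ast)$, take $h(0,x)=-ux$ with $\rho_-(\kappa)<u<\rho_+(\kappa)$. Lemma \ref{lem:macro}(a) and (b) give $h(t,0)=h(t,1)+u=\kappa t$. So the mass equals $u$.

If $\kappa=j(\rho_\ast)$, take $h(0,x)=-\min(x,y)$ with $y\in(0,1)$. Lemma \ref{lem:macro}(b) gives $h(t,x)\geq-y+j(u)t-u(x-y)$ for all $u\in[0,1]$. Together with \eqref{eq:Lax}, this yields $h(t,x)=-y+tj^\ast((x-y)/t)$. The mass is $t\big(j^\ast(-y/t)-j^\ast((1-y)/t)\big)$. It is strictly increasing in $y$, since $j^\ast$ is convex, and strictly convex near $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ASEP}]
The open ASEP satisfies (A1)--(A3) with $\omega=(1-q)\eta(0)$ and $j(\rho)=(1-q)\rho(1-\rho)$. The density $u=1/(1+a)$ solves $\alpha(1-u)-\gamma u=j(u)$. Suppose first that $a\geq1$. For a local function $f$ on the half-line, the bulk contributes $(1-q)\nu_u[(u-\eta(1))f]$ to $\nu_u[\cL f]$, and the boundary contributes the opposite amount. So $\nu_u$ is stationary, and Theorem \ref{thm:phase} gives $\kL=j(u)$.

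If $a<1$, lower the entry rate to $\gamma+(1-q)/2$, for which $a=1$. Under the basic coupling, this can only lower the height function. Lemma \ref{lem:inflow} then gives $\kL=j(\frac12)$. In both cases, and using symmetry for the right end,
\[
 \kL=(1-q)\frac{\hat a}{(1+\hat a)^2},\qquad\kR=(1-q)\frac{\hat b}{(1+\hat b)^2}.
\]
For $b>\hat a$, we have $\kR<\kL$ and $\rho_+(\kR)-\rho_-(\kR)=(b-1)/(b+1)$. Substituting into \eqref{eq:main} gives the result.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:entropy}}\label{app}

Let $\pi_t$ be the law of the closed process. It has full support for all $t$. Below, ``on average'' refers to the expectation together with the uniform average over $t\leq T$ and over the sites $x$ near the support of $w$.

\emph{Step 1: dissipation.} Let $\Psi(z)=z-1-\log z\geq(\sqrt z-1)^2$, and set
\[
 \mathcal D_x(t)=\E\big[\rate_x\,\Psi\big(\pi_t(\eta^x)/\pi_t(\eta)\big)\big].
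\]
By (A2),
\[
 \frac d{dt}\E\log\pi_t(\eta)=\sum_x\E[\rate_x\nabla_x\log\pi_t]=\sum_x\E[\omega_{x+1}-\omega_x]-\sum_x\mathcal D_x .
\]
The first sum telescopes, and $|\E\log\pi_t(\eta)|\leq CT$. Hence $\int_0^T\sum_x\mathcal D_x\,dt\leq CT$. In other words, $\mathcal D_x=O(1/T)$ on average.

\emph{Step 2: local equilibrium.} Let $p$ be the conditional law of $\eta$ on the block $[x-R,x+R]$, given the sites to its left. Let $\phi=\phi_{x-R}$. We claim that
\begin{equation}\label{eq:LE}
 \|p-\nu_\phi\|_{\mathrm{TV}}\to0\qquad\text{on average}.
\end{equation}
Fix $m$ and a much larger $l$. Let $p'$ be the conditional law of the $l$ sites starting at $x-R-m$, given the sites to their left. Consider a bond $y$ inside this longer block. By (A1) and convexity, the expected squared Hellinger distance between $p'$ and its image under the exchange at $y$ is at most $C\mathcal D_y$.

Let $T\to\infty$ and then $l\to\infty$. Every limit point of $p'$ is exchangeable, so by de Finetti's theorem it is a mixture of Bernoulli measures. Under such a mixture, condition on the first $m$ sites. The law of the next $2R+1$ sites then has expected distance at most $C/\sqrt m$ from the Bernoulli measure with the empirical density of those $m$ sites. This expected distance is a continuous function of $p'$, and the conditional law in question is $p$. Letting $m\to\infty$, we see that $p$ is on average close to a Bernoulli measure. Its first marginal is $\phi$, which proves \eqref{eq:LE}.

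\emph{Step 3: the time derivative.} Write the affine part of $S$ as $a_1u+a_0$, and set
\[
 i_n=\log\pi_t\big(\eta(n)\mid\eta(y),\,y<n\big)+a_1\eta(n)+a_0,\qquad W_n=w\Big(\frac tT,\frac nT,\frac{H(n-1)}T\Big).
\]
Given the sites to the left of $n$, the weight $W_n$ is determined, $i_n$ has mean $S(\phi_n)$, and $\partial_ti_n$ has mean zero. Therefore
\[
 T\Phi'(t)=\frac1T\sum_n\E[w_tS(\phi_n)]+\sum_x\sum_n\E\big[\rate_x\nabla_x(W_ni_n)\big].
\]
Fix $x$. The terms with $n<x$ vanish. For $n>x+R$, the exchange changes neither $W_n$ nor $\eta(n)$, and $\rate_x$ is determined by the sites to the left of $n$. Given these sites, the mean of $\nabla_xi_n$ is minus a relative entropy. So these terms are non-positive.

For $x\leq n\leq x+R$, we compare $W_n$ with $\bar W_x:=W_{x-R+1}$, which the exchange does not affect. Let $\sigma$ be the configuration on the block. Then $\nabla_x\sum_{n=x}^{x+R}i_n=\log(p(\sigma^x)/p(\sigma))$. Using $\log z\leq z-1$ and (A2),
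\[
 \E\Big[\rate_x\bar W_x\nabla_x\sum_{n=x}^{x+R}i_n\Big]\leq\E\big[\bar W_x(\omega_{x+1}-\omega_x)\big].
\]
After summation by parts, the double sum is at most
\begin{equation}\label{eq:rest}
 \sum_x\E\Big[\rate_x\sum_{n=x}^{x+R}\nabla_x\big((W_n-\bar W_x)i_n\big)-(\bar W_x-\bar W_{x-1})\omega_x\Big].
\end{equation}

\emph{Step 4: replacing $p$ by $\nu_\phi$.} Evaluate the partial derivatives $w_x$ and $w_z$ at the argument of $W_{x-R}$, so that they are determined by the sites to the left of the block. By Taylor's formula, $T(W_n-\bar W_x)=G_n+O(1/T)$, where
\[
 G_n=\sum_{x-R<y<n}\big(w_x-w_z\eta(y)\big).
\]
So, to leading order, $T$ times the conditional mean of a summand in \eqref{eq:rest} is
\[
 F(p):=p\Big[\rate_x\sum_{n=x}^{x+R}\nabla_x(G_ni_n)-\big(w_x-w_z\eta(x-R)\big)\omega_x\Big].
\]
Write $p(\sigma_{\leq n})$ for the probability of the part of $\sigma$ up to site $n$. Then $F$ is a linear combination, with bounded coefficients, of terms of three kinds:
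\[
 p(\sigma),\qquad p(\sigma)\log p(\sigma_{\leq n}),\qquad\rate_x(\sigma)p(\sigma)\log p(\sigma^x_{\leq n}).
\]
The first two kinds are continuous on the closed simplex of laws $p$. The third becomes continuous once we replace the factor $p(\sigma)$ by $p(\sigma^x)$. To estimate the cost of this replacement, let $a=p(\sigma)$, $b=p(\sigma^x)$ and $\psi=a\Psi(b/a)$. We claim that
\[
 |a-b|\log(1/b)\leq C(\psi+\sqrt\psi).
\]
If $b\geq a/4$, this follows from $|a-b|\leq3\sqrt{b\psi}$. If $b<a/4$, it follows from $\psi\geq a/4$ and $a\log(1/b)\leq a\log(1/a)+\psi+a$.

By convexity, $\sum_\sigma\rate_x(\sigma)\psi$ has expectation at most $\mathcal D_x$. So by Step 1, the cost tends to zero on average. The same bound shows that the Taylor remainder is negligible. By \eqref{eq:LE} and uniform continuity, $F(p)=F(\nu_\phi)+o(1)$ on average.

\emph{Step 5: identifying the flux.} For $p=\nu_\phi$, we have $i_n=S'\eta(n)+S-\phi S'$, where $S$ and $S'$ are evaluated at $\phi$. Only $n=x$ and $n=x+1$ contribute to the sum in $F$, and $G_{x+1}-G_x=w_x-w_z\eta(x)$. Checking the two cases with $\eta(x)\neq\eta(x+1)$, we find
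\[
 \sum_{n=x}^{x+R}\nabla_x(G_ni_n)=\big(\eta(x)-\eta(x+1)\big)\big(w_xS'+w_z(S-\phi S')\big).
\]
With $\Omega(\phi)=\nu_\phi[\omega]$, it follows that
\[
 F(\nu_\phi)=w_x(jS'-\Omega)+w_z\big(jS-\phi(jS'-\Omega)\big).
\]
Finally, multiply (A2) by $\sum_yy(\eta(y)-\phi)$, with $y$ ranging over a large interval, and integrate against $\nu_\phi$. After a change of variables, the left-hand side gives $j(\phi)$. The right-hand side gives $\sum_y\mathrm{Cov}_{\nu_\phi}(\omega,\eta(y))=\phi(1-\phi)\Omega'(\phi)$. Hence $\Omega'=jS''$, and $jS'-\Omega$ is a primitive of $S'j'$. We may add a constant to $\omega$, so we can assume that $jS'-\Omega=Q$. Summing over $x$ and integrating over $t$ completes the proof. \qed

\end{document}
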